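\documentclass[preprint,12pt]{elsarticle}
\usepackage{amsmath,amsthm,amssymb}
\usepackage{hyperref}

\newcommand{\eps}{\varepsilon}
\newcommand{\E}{\mathbb E}
\newcommand{\pr}{\mathbb P}
\newcommand{\A}{\mathcal A}
\newcommand{\B}{\mathsf B}
\newcommand{\Lc}{\mathcal L}
\newcommand{\Sc}{\mathcal S}
\newcommand{\Ec}{\mathcal E}
\newcommand{\av}[1]{\langle #1\rangle}
\DeclareMathOperator{\osc}{osc}

\newtheorem{theorem}[equation]{Theorem}
\newtheorem{lemma}[equation]{Lemma}
\newtheorem{proposition}[equation]{Proposition}
\newtheorem{corollary}[equation]{Corollary}
\newdefinition{definition}[equation]{Definition}
\newdefinition{remark}[equation]{Remark}
\numberwithin{equation}{section}

\begin{document}

\title{Tracers in a Steady Random Flow, Trapping in Eddies and their Fractional Kinetic Limit of Index $1/3$}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{abstract}
Continuous time random walk (CTRW) models of subdiffusion postulate independent waiting times with a power law tail.
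We derive such a model, together with its exponent, from a medium which contains no heavy-tailed ingredient.
A tracer with small molecular diffusivity $\kappa$ moves in a steady incompressible planar flow, whose stream function interpolates independent uniform values on the triangular lattice.
We show that on every time scale from $\kappa^{-7/13-\eps}$ to $o(1/\kappa)$, a tracer released on a long streamline converges to a Brownian motion time-changed by an independent inverse stable subordinator of index $1/3$.
In particular, it ages according to the generalized arcsine law.
The index is determined by the two-arm and four-arm exponents of critical percolation.
\end{abstract}

\maketitle

\section{Introduction}

A particle which alternates between independent random jumps and independent random rests performs a continuous time random walk (CTRW) \cite{MW}.
If the jumps are centred with finite variance and the rests have a power law tail of index $\alpha\in(0,1)$, the scaling limit is the fractional kinetics process $B_{L_t}$. Here $B$ is a Brownian motion and $L$ is the inverse of an independent $\alpha$-stable subordinator.
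This is the standard model of subdiffusion \cite{MK} and of ageing \cite{Bou}.
Its limit theory is well developed \cite{MS,SH}. In particular, Straka and Henry \cite{SH} carry the age and the remaining lifetime of the walker to the limit, and leave open their connection with ageing in physical systems.
That theory takes the power law and the independence as given. In the derivations of fractional kinetics for trap and conductance models \cite{BC,BaC}, the power law is still built into the medium.

A natural source of waiting times is the trapping of a tracer in the eddies of a steady flow.
For periodic cellular flows, fractional kinetics of index $1/2$ was predicted in \cite{YPP} and proved by Hairer, Iyer, Koralov, Novikov and Pajor-Gyulai \cite{HIKNP}, following \cite{HKP}.
In a random flow there are no cells. The streamlines are percolation interfaces, and eddies of all sizes are nested in each other.
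Isichenko, Kalda and their coauthors used this picture to predict an effective diffusivity $D\approx\kappa^{3/13}$ at small molecular diffusivity $\kappa$; see the review \cite{Isi}. Fannjiang and Papanicolaou \cite{FP} supported this law by variational arguments, under hypotheses on the level lines.

In this paper we find the limit process for a random flow.
The stream function interpolates independent uniform values on the triangular lattice, and the tracer starts at a typical point of the streamlines of diameter at least $\xi=\kappa^{-4/13}$.
We prove (Theorem~\ref{th:main}) that if $\kappa^{-7/13-\eps}\le T=o(1/\kappa)$, then
\[
 (2D\kappa^{-2/3}T^{1/3})^{-1/2}\,X_{Tt}\ \Rightarrow\ B_{L_t},\qquad\text{with index }\alpha=1/3 .
\]
We know of no earlier prediction of this index. It can be understood as follows.
In time $T$ the tracer changes its level of the stream function by $(\kappa T)^{1/2}$. This is the width $r^{-3/4}$ of the critical window at the length $r=(\kappa T)^{-2/3}$.
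The streamlines within its reach therefore fill a fraction $r^{-3/4}r^{-1/4}=(\kappa T)^{2/3}$ of the plane.
The tracer advances only on the longest of them, and the time spent there is proportional to $T/T^{2/3}$.
The argument applies when $1\ll r\ll\xi$, that is, when $\kappa^{-7/13}\ll T\ll1/\kappa$.

Section 2 defines the model and describes the geometry of its streamlines.
In section 3 we show that solutions of the advection-diffusion equation are nearly constant on long streamlines.
Section 4 proves that the flow homogenizes just above the length $\xi$, and section 5 that the eddies have a scaling limit.
We identify the waiting time law in section 6 and prove the limit theorem and the ageing law in section 7.

\section{Streamlines and Percolation}

\paragraph{The model}
Shift the triangular lattice with unit edges by a uniform random vector, and give its sites independent values $\omega_z$, uniform on $[-\frac12,\frac12]$.
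Let $H$ be affine on each triangle, with $H(z)=\omega_z$. Then $H$ is stationary and $|\nabla H|\le2$. Independence is always meant conditionally on the shift.
With $\nabla^\perp=(-\partial_2,\partial_1)$ and a planar Brownian motion $\mathsf W$, the \textbf{tracer} and its generator are
\[
 dX_t=\nabla^\perp H(X_t)\,dt+\sqrt{2\kappa}\,d\mathsf W_t,\qquad \Lc=\kappa\Delta+\nabla^\perp H\cdot\nabla .
\]
The adjoint $\Lc^*$ belongs to $-H$, so every result on $\Lc$ holds for $\Lc^*$.
Solutions of $\Lc f=g$ with locally bounded $g$ lie in $W^{2,p}_{\rm loc}$ for all $p<\infty$, and hence in $C^1$.
We write $E_x$ for expectation given $H$ and $X_0=x$.
For a stationary field $g$ and a stationary set $A$, put $\av g=\E g(0)$ and $\av{g;A}=\av{g\mathbf 1_A}$.
The mean of $g$ over a set $Q$ is $[g]_Q$, and $\B(x,n)$ is a disc. Constants $C$ and $c_0$ may change from line to line.

A \textbf{streamline} is a connected component of a level set of $H$. Almost surely all streamlines are bounded and contain at most one site.
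A streamline without a site is a simple closed polygon $\gamma$, with interior $\gamma^\circ$. A streamline through a site $z$ consists of at most three loops joined at $z$, its \textbf{petals}.
Let $\A_n$ be the union of the streamlines of diameter at least $n$. It is closed, and we call the components of its complement \textbf{eddies}.

\begin{lemma}\label{lem:eddy}
An eddy of $\A_n$ has diameter at most $n$. Its boundary is connected and lies in one streamline of $\A_n$.
\begin{proof}
Fill in every streamline of diameter less than $n$. Two filled streamlines are nested or disjoint, and each lies in the interior of a larger one, bounded by a nearby level curve. So an eddy is an increasing union of Jordan domains bounded by level curves of diameter less than $n$.
\end{proof}
\end{lemma}

\paragraph{Arm estimates}
At level $c$, call $z$ open if $\omega_z>c$ and closed otherwise. The streamlines of level $c$ are the interfaces of this site percolation.
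Let $\pi_j^c(m,n)$ be the probability of $j$ arms of both colours, alternating if $j=4$, across an annulus with radii $1\le m\le n/2$. Uniformly in $c$,
\begin{equation}\label{eq:arms}
 \pi^c_j(m,n)\le C(m/n)^{\alpha_j}e^{-c_0n|c|^{4/3}},\qquad(\alpha_2,\alpha_3,\alpha_4)=(\tfrac14,\tfrac23,\tfrac54).
\end{equation}
For $|c|\le Cn^{-3/4}$ the Russo--Seymour--Welsh (RSW) bounds hold up to length $n$, and $\pi_2^c(1,n)\ge c_0n^{-1/4}$. In the same range, two and three alternating arms in a half-plane have probabilities at most $Cm/n$ and $C(m/n)^2$.
These facts combine the exponents of \cite{SW}, in the sharp form of \cite{DGLZ}, with Kesten's near-critical theory \cite{Kes,Nol}.
By \cite{DGLZ}, moreover, $n^{\alpha_j}\pi^0_j(1,n)$ has a positive limit for $j=2,4$.

\begin{lemma}\label{lem:area}
We have $\pr(0\in\A_n)\asymp1/n$. Put $\beta_n=\mathbf 1_{\A_n}/\pr(0\in\A_n)$. For a square or disc $Q$ of size $Nn$, where $N\ge1$, we have $\E([\beta_n]_Q-1)^2\le CN^{-2}$.
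\begin{proof}
Let $m_\Delta(c)$ be the time in which the flow crosses the triangle $\Delta$ at level $c$. The area of $\A_n\cap\Delta$ is the integral of $m_\Delta$ over the levels at which the streamline through $\Delta$ lies in $\A_n$.
Since $m_\Delta(c)\le C/\osc_\Delta H$, its second moment is bounded in $c$.
The first claim follows by integrating the two-arm estimates over $c$.
Two triangles at distance $l\le 2n$ both lie on such streamlines with probability at most $Cl^{-1/2}(l/n)^{1/4}e^{-c_0n|c|^{4/3}}$.
Summation and Minkowski's inequality in $c$ give $\E|\A_n\cap\B(0,n)|^2\le Cn^2$. Finally, $\A_n$ has range of dependence $Cn$.
\end{proof}
\end{lemma}

For an interval $I$ of levels, \textbf{relaxed arms} are an open arm at level $\inf I$ and a closed arm at level $\sup I$. They need not be disjoint. The next lemma adapts the stability argument of \cite{GPS18}.

\begin{lemma}\label{lem:relaxed}
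Suppose that $|I|n^{3/4}\le c_0$.
\begin{enumerate}[i.]
\item Relaxed arms cross an annulus with radii $m<n$ with probability at most $C(m/n)^{1/4}$.
\item Let $c\in I$, and let the triangle $\Delta$ lie in the central half of a disc $U$ of radius $n$. The probability that relaxed arms join the vertices of $\Delta$ to $\partial U$, while no streamline of level $c$ joins $\Delta$ to $\partial U$, is at most $C|I|n^{1/2}$.
\end{enumerate}
\begin{proof}
Let $q(m,n)$ be the probability in i. If relaxed arms exist but one arm is missing at level $c$, then some site $z$ with $\omega_z\in I$ is pivotal for that arm at level $\omega_z$.
Suppose that $z$ is at distance about $2^j$ from the centre and at distance $l$ from the boundary of the annulus. Then it has four arms up to distance $c_0\min(l,2^j)$, and three arms from $2l$ to $c_02^j$.
By \eqref{eq:arms}, these probabilities sum over such $z$ to at most $C2^{3j/4}$. The other annuli are independent, so
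\[
 q(m,n)\le C(m/n)^{1/4}+C|I|\sum_{m/2\le2^j\le n}2^{3j/4}\,q(m,2^{j-2})\,q(2^{j+3},n),
\]
where $q=1$ for an empty annulus. Induction on $n/m$ gives i. The same sum, started from the vertices of $\Delta$, gives ii.
\end{proof}
\end{lemma}

Let $d_r(x)$ be the infimum of $r^{3/4}\int|dH|$ over paths from $x$ to $\A_r$. It is constant on streamlines, and $|\nabla d_r|\le2r^{3/4}$.

\begin{lemma}\label{lem:reach}
For every $a>0$,
\[
 \sup_{r\ge1}r\av{e^{-ad_r}}<\infty,\qquad\lim_{\rho\to0}\limsup_{r\to\infty}r\av{e^{-ad_r};\A_{\rho r}^\complement}=0 .
\]
\begin{proof}
Let $y\ge1$ and $n=c_0y^{-4/3}r$, with $c_0$ small. If $d_r(0)<y$, there are relaxed arms from the triangle of $0$ to distance $n$, for the interval $H(0)\pm yr^{-3/4}$.
The density of $H(0)$ is bounded. Given $H(0)=c$, the annulus with radii $n/2$ and $n$ contributes a factor $Ce^{-c_0n|c|^{4/3}}$, by exponential decay for the minority colour.
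So Lemma~\ref{lem:relaxed}.i gives $\pr(d_r(0)<y)\le C/n\le Cy^{4/3}/r$.

If also $0\notin\A_{\rho r}$ and $\rho$ is small, use Lemma~\ref{lem:relaxed}.ii up to distance $\rho r$. This gains a factor $Cy\rho^{3/4}$.
Fixing $H(0)$ does no harm here. Indeed, on the event that a vertex $z$ of the triangle has its value in a given interval $I$, the density of $H(0)$ is at most $C|I|/|z|$, which is integrable over the shift.
Now integrate over $y$.
\end{proof}
\end{lemma}

\paragraph{Good discs}
Let $K$ be large and $n\ge K^{1000}$. Put $\B_j=\B(0,jKn)$ and
\[
 s=n/1000,\quad s_0=K^{-80}n,\quad W=[-Kn^{-3/4},Kn^{-3/4}],\quad\eta=K^{-300}n^{-3/4}.
\]

\begin{definition}
A \textbf{gate} is a triangle whose three values have modulus at least $K^{-30}$ and are not all of one sign. It is \textbf{wide} if they have modulus at least $1/4$.
A gate is \textbf{stable} unless it meets a petal of diameter less than $s_0$ of a streamline in $\A_s$.
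A site in $\A_s$ is \textbf{major} if it has two petals of diameter at least $s_0$.
The event $\mathcal G(n,K)$ says that:
\begin{enumerate}[(G1)]
\item $H\in W$ on $\A_s\cap\B_4$.
\item Every arc of a streamline in $\B_4$ of diameter at least $s$ crosses at least $K^{-4}n^{7/4}$ wide gates.
\item The values of distinct major sites in $\B_4$ differ by at least $\eta$.
\item At most $K^{-52}n^{7/4}$ gates in $\B_4$ are unstable.
\item $\A_s\cap\B_4$ has area at most $K^4n$, of which at most $K^{-20}n$ lies outside the stable gates.
\end{enumerate}
\end{definition}

\begin{proposition}\label{prop:good}
The event $\mathcal G(n,K)$ depends only on the sites in $\B_5$ and has probability at least $1-C/K$.
\begin{proof}
Locality is clear. If (G1) fails, there is a path of the minority colour and of diameter $s/2$ at an endpoint of $W$. This has probability at most $CK^2e^{-c_0K^{4/3}}$.

For (G3), take two sites at distance $l$, with given values. Both are major with probability at most $Cl^{-5/2}(l/s_0)^{5/4}$ if $l\le s_0$, and at most $Cs_0^{-5/2}$ otherwise.
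So the expected number of offending pairs with values in $W$ is at most $C(Kn)^4s_0^{-5/2}|W|\eta\le C/K$.

For (G4), let a triangle $\Delta$ lie at distance $l$ from a site $z$ and meet one of its petals, while another petal has diameter at least $s/3$.
At level $\omega_z$ there are then two arms around $\Delta$ and four arms around $z$ up to distance $l/3$, and two arms from $2l$ to $c_0s$. This has probability at most $Cl^{-5/4}s^{-1/4}$.
Summing over $l\le s_0$, we see that it happens for some $z$ with $\omega_z\in I$ with probability at most
\begin{equation}\label{eq:cut}
 C|I|\,s_0^{3/4}s^{-1/4}.
\end{equation}
With $I=W$, the expected number of such triangles is at most $CK^{-57}n^{7/4}$.

A gate meets $\{H\in W\}$ in area at most $CK^{31}n^{-3/4}$. The part of $\A_s\cap\B_4$ outside all gates has expected area at most $CK^{-28}n$, by the density bound in the proof of Lemma~\ref{lem:reach}. With Lemma~\ref{lem:area}, this gives (G5).

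For (G2), it suffices to treat arcs of diameter $s/2$ without a site. Put $l=s/K^2$, so that $|W|l^{3/4}\le CK^{-1/2}$.
Let $U$ be a smooth convex domain obtained by capping the short sides of an $l\times3l$ rectangle. A \emph{crossing} is a level curve in $U$ joining the two long sides.
At level $0$, each crossing is part of the percolation interface between the two caps. This interface converges uniformly to a continuous curve when each step takes time $l^{-7/4}$ \cite[th.~1.4]{HLS}.
Given the colours, each of its triangles is a wide gate with probability $1/8$, with bounded range of dependence.
Hence, with probability close to $1$ if $b>0$ is small, every crossing of level $0$ has $2bl^{7/4}$ wide gates.

Now move the level through $W$. When a crossing passes a site $z$ at distance $j$ from $\partial U$, it keeps its ends and only gains or loses petals, unless $z$ has four arms to distance $j/2$.
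By the half-plane two-arm bound, the expected number of these exceptions is at most
\[
 C|W|\sum_{1\le j\le Cl}l\,j^{-5/4}(j/l)\le CK^{-1/2}.
\]
By \eqref{eq:cut}, with both lengths of order $l$, the expected number of gates lost with petals is at most $CK^{-1/2}l^{7/4}$.
So, with probability close to $1$, all crossings at all levels in $W$ have $bl^{7/4}\ge K^{-4}n^{7/4}$ wide gates.

Tile the plane by squares of side $l$. Call a square bad if this property fails for one of the four rectangles around it. Bad squares are rare and have bounded range of dependence.
An arc violating (G2) gives a path of $c_0K^2$ bad squares, and Peierls' argument bounds the probability of this by $K^Ce^{-c_0K^2}$.
\end{proof}
\end{proposition}

A \textbf{long arc} is an arc of a streamline in $\B_3$ which contains no site and has diameter at least $10s$.

\begin{lemma}\label{lem:track}
Assume $\mathcal G(n,K)$. Let $\alpha\subset\B_3$ be an arc of a streamline, of diameter at least $5s$ and with ends in stable gates. Let $I$ be an interval which contains its level, but not the value of any major site within distance $2s$ of $\alpha$.
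Then for each $c\in I$ there is an arc $\alpha_c$ of level $c$, within distance $2s$ of $\alpha$, which crosses the same stable gates.
\begin{proof}
As the level moves, the arc deforms continuously until it meets a site. If the site is not major, all its petals but one have diameter less than $s_0$. They meet no stable gate, and the arc only gains or loses some of them.
By (G2) and (G4), every piece of diameter $s$ contains a stable gate. So the arc stays within $2s$ of $\alpha$ and never meets a major site.
\end{proof}
\end{lemma}

We record two consequences. First, by (G3), a long arc can be followed in this way through a level interval of length $\eta/3$, on one side of its own level.
Each of its stable gates thus contains an area $K^{-C}n^{-3/4}$ of $\A_s$. By (G5),
\begin{equation}\label{eq:count}
 \text{at most $K^Cn^{7/4}$ stable gates lie on long arcs.}
\end{equation}
Second, for a site $z$ with $\B(z,16s)\subset\B_3$, call the arcs of its streamline from $z$ to $\partial\B(z,15s)$ the \textbf{legs} of $z$. Between two cyclically consecutive legs there are only closed petals, so the two sectors next to these legs have the same sign of $H-\omega_z$. Moving the level slightly in that direction shows that
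\begin{equation}\label{eq:legs}
 \text{two consecutive legs are followed arbitrarily closely by one long arc.}
\end{equation}

\section{Two Estimates along Long Streamlines}

In this section we assume $\mathcal G(n,K)$ with $n\le\xi=\kappa^{-4/13}$. We let $f\in C^1\cap W^{2,2}(\B_4)$, and take norms over $\B_4$.

One vertex of a gate differs in sign from the other two. Join it to the point with parameter $\sigma\in[0,1]$ on the opposite side. The part $\tau_\sigma$ of this segment on which $H\in2W$ is called a \textbf{transversal}.
The coordinates $(\sigma,H)$ on the union of the transversals are bi-Lipschitz with constant $K^C$.

\begin{lemma}\label{lem:flux}
Let a long arc be followed, as above, through a level interval $I$. Let $\tau,\tau'$ be transversals of two of its stable gates, which meet the arc at $x,x'$. Then
\begin{align*}
 |f(x)-f(x')|\le{}&\Big(1+\frac{3\kappa}{|I|}\Big)\int_{(\tau\cup\tau')\cap\{H\in I\}}|\nabla f|\\
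 &+\frac{CK^2\kappa n^{1/2}}{|I|^2}\|\nabla f\|_2+\frac3{|I|}\|\Lc f\|_1 .
\end{align*}
\begin{proof}
By the coarea formula and (G5),
\begin{equation}\label{eq:coarea}
 \int dc\int_{\A_s\cap\B_4\cap\{H=c\}}|\nabla f|\le2K^2n^{1/2}\|\nabla f\|_2 .
\end{equation}
Choose $c$ and $c'$ in the first and last thirds of $I$ at which the inner integral is at most its mean over that third.
The arcs $\alpha_c,\alpha_{c'}$ and the two transversals bound a Jordan domain $\Omega\subset\B_4$.
Integrate $\Lc f=\operatorname{div}(\kappa\nabla f+f\nabla^\perp H)$ over $\Omega$. The flow is tangent to the arcs, so
\[
 \Big|\int_c^{c'}(f|_\tau-f|_{\tau'})\,dH\Big|\le\kappa\int_{\partial\Omega}|\nabla f|+\|\Lc f\|_1 .
\]
Divide by $c'-c$ and compare $f(x),f(x')$ with the two averages.
\end{proof}
\end{lemma}

If $\Lc u=0$ in a disc, its \textbf{conjugate} $v$ is defined by $\nabla v=\kappa\nabla^\perp u+H\nabla u$. The map $(u,v)$ has Jacobian $\kappa|\nabla u|^2$. It is quasiregular, and hence constant or open \cite{AIM}.

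Let $\mathcal V$ be the set of stable gates which contain a point of $\A_n\cap\B_2$ lying at least $20s$ from the site of its streamline, if there is one.

\begin{proposition}\label{prop:poincare}
Put $\epsilon=n^{-5/4}\|\nabla f\|_2+n^{3/4}\|\Lc f\|_1$.
\begin{enumerate}[i.]
\item There is a value $\hat f$ of $f$ such that
$\sum_{\Delta\in\mathcal V}\int_0^1\sup_{\tau_\sigma}|f-\hat f|\,d\sigma\le K^Cn^{7/4}\epsilon$.
\item If $\Lc f=0$ and $v$ is the conjugate of $f$, then $\osc_{\B_1}(f,n^{3/4}v)\le K^C\epsilon$.
\end{enumerate}
\begin{proof}
i. By the Cauchy--Schwarz inequality,
\begin{equation}\label{eq:calm}
 \sum_{\text{gates}}\int_0^1\Big(\int_{\tau_\sigma}|\nabla f|\Big)^2d\sigma\le K^Cn^{7/4}\epsilon^2 .
\end{equation}
So all but $K^{-5}n^{7/4}$ of the stable gates have a transversal with $\int_\tau|\nabla f|\le K^C\epsilon$. Call these gates \emph{calm}, and fix such a transversal in each.
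Form a graph on the calm gates which lie on long arcs, two being adjacent if they lie on a common long arc.
By Lemma~\ref{lem:flux} with $|I|=\eta/3$, and since $\kappa n^{13/4}\le1$, the values of $f$ on adjacent transversals differ by at most $K^C\epsilon$.
All degrees exceed $K^{-5}n^{7/4}$, by (G2) and (G4). In view of \eqref{eq:count}, every component of the graph has diameter at most $K^C$.

We show that only one component matters. For $x\in\A_n$ with $|x|\le2Kn+n$, let $\Gamma_x$ be the component of $x$ in the intersection of its streamline with $\overline{\B(x,n/2)}$.
It meets calm gates at distance at least $20s$ from the site $z$ of the streamline, and all of these belong to one component.
Indeed, two of them which are not separated by $z$ lie on a common long arc. Otherwise each is adjacent to a calm gate on a leg of $z$, and \eqref{eq:legs} connects all the legs.
Label $x$ by this component.

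The label is locally constant. To see this, let $x_i\to x$ in $\A_n$. Choose a calm gate which is joined to $x_i$ along its streamline within $\B(x_i,n/4)$, and is more than $20s$ from the sites of the streamlines of both $x_i$ and $x$.
Along a subsequence this gate is fixed, and then it meets $\Gamma_x$.
By Lemma~\ref{lem:eddy}, we may give each eddy the label of its boundary. The result is locally constant on $\B_2$, and hence constant.

Let $\hat f$ be a value of $f$ on a transversal of this main component. Every gate of $\mathcal V$ shares a long arc with a gate of the main component.
So Lemma~\ref{lem:flux} gives $\sup_\tau|f-\hat f|\le K^C(\epsilon+\int_\tau|\nabla f|)$ for each of its transversals. Now use \eqref{eq:count} and \eqref{eq:calm}.

ii. Assume that $\epsilon>0$ and $\hat f=0$. Put $w=v-Hf$, so that $\nabla w=\kappa\nabla^\perp f-f\nabla H$.
By \eqref{eq:coarea}, outside a set of exceptional levels of measure $\eta/100$, the function $w$ varies by at most $K^Cn^{-3/4}\epsilon$ along any streamline in $\A_s\cap\B_4$.
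The same bound holds along the transversals of the main component. After adding a constant to $v$, we therefore have
\begin{equation}\label{eq:line}
 |v-Hf|\le K^Cn^{-3/4}\epsilon
\end{equation}
on these transversals, and at all points of $\A_n\cap\B_2$ whose level is not exceptional.

Put $F=(f,n^{3/4}v)$. Suppose that $|F(x_0)|>N\epsilon$ for some $x_0\in\B_1$, where $N$ is a large power of $K$.
Let $\Sigma$ be the open sector of angle $1/N$ around $F(x_0)$, with the closed disc of radius $N\epsilon$ removed.
The component of $x_0$ in $F^{-1}(\Sigma)$ is not relatively compact in $\B_3$. Otherwise its image would be bounded, and both open and closed in $\Sigma$.
So there is a path $P$ from $x_0$ to $\partial\B_2$ with $F(P)\subset\Sigma$.

The set $J=H(P\cap\A_n)$ is an interval, by Lemma~\ref{lem:eddy}. By \eqref{eq:line} and (G1), its non-exceptional levels lie within $K^Cn^{-3/4}/N$ of each other. Hence $|J|\le\eta/50$.
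At most one major site has its value within $\eta/4$ of $J$. Choose $y\in P\cap\A_{4n}$ at distance more than $10n$ from that site and from $\partial\B_2$.
On its streamline, take an arc $\alpha$ of diameter about $3n/2$ with calm gates at both ends. Let it pass through $y$ or, if $y$ lies on a petal of diameter less than $s_0$, through the site of that petal.

Lemma~\ref{lem:track} gives arcs $\alpha_c,\alpha_{c'}\subset\A_n$ with $c<\inf J$ and $c'>\sup J$. With the two end transversals they form a Jordan curve of diameter less than $2n$.
The rest of the streamline of $y$ is too large to lie inside this curve, so $\alpha$ and $y$ lie inside it.
The path $P$ must leave, and it cannot cross $\alpha_c$ or $\alpha_{c'}$. So it crosses an end transversal, where $|F|\le K^C\epsilon$. This is a contradiction.
\end{proof}
\end{proposition}

\section{Homogenization}

For each unit vector $e$ there is a solution of $\Lc u_e=0$, linear in $e$, whose gradient is stationary and square integrable with mean $e$ \cite{FP96}.
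The \textbf{effective diffusivity} $D=\kappa\av{|\nabla u_e|^2}$ does not depend on $e$, by the rotational symmetry of the lattice.
A reflection $\iota$ maps $(H,u,v)$ to $(-H\circ\iota,u\circ\iota,-v\circ\iota)$. This symmetry and the div-curl identity give $\av{\nabla v_e}=De^\perp$. Put
\[
 h=\kappa^{3/13}=\xi^{-3/4},\quad\Theta=\log^4(1/\kappa),\quad\ell=\lceil\xi\Theta^{1/2}\rceil,\quad g_e=\kappa|\nabla u_e|^2/D .
\]
For a solution $u$, put $F=(u,v/h)$. Its Jacobian is $J=\kappa|\nabla u|^2/h$.
An event is \textbf{overwhelming} if it fails with probability $O(\kappa^p)$ for every $p$.

\begin{lemma}\label{lem:osc}
On an overwhelming event, for all $|x|\le\kappa^{-2}$, all $\ell\le l\le\kappa^{-2}$ and all solutions in $\B(x,3l)$,
\[
 (\osc_{\B(x,l)}F)^2\le C\Theta\int_{\B(x,3l)}J .
\]
\begin{proof}
Fix a large constant $K$. On a translate of $\mathcal G(\xi,K)$, Proposition~\ref{prop:poincare}.ii gives $(\osc_{\B_1}F)^2\le C\int_{\B_4}J$.
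By Proposition~\ref{prop:good} and Peierls' argument, an annulus with radii and width of order $\ell$ contains a circuit of overlapping good discs, except with probability $e^{-c_0\log^2(1/\kappa)}$.
The circuit has at most $C\Theta$ discs. The Cauchy--Schwarz inequality bounds the oscillation along it, and the bound extends to the inside because $F$ is open.
For larger $l$, use a ring of $O(l/\ell)$ discs of radius $\ell$ which carries a fraction $O(\ell/l)$ of the integral.
\end{proof}
\end{lemma}

The next proof borrows coarse-grained matrices and a pigeonhole argument from Armstrong and Kuusi \cite{AK}. We have no ellipticity bound at small scales of the kind assumed there, and we use the topological degree of $F$ in its place.

\begin{proposition}\label{prop:hom}
We have $(C\Theta)^{-1}\le D/h\le C\Theta$. If $\xi\kappa^{-\eps}\le l\le\kappa^{-1}$ for a fixed $\eps>0$, then as $\kappa\to0$,
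\[
 [g_e]_{\B(0,l)}\to1\text{ in }L^1,\qquad l^{-1}\osc_{\B(0,l)}(u_e-e\cdot x)\to0\text{ in probability.}
\]
\begin{proof}
Condition on the shift. Put $N=\lceil\Theta^{20}\rceil$, and use nested tilings by equilateral lattice triangles of side $\ell N^j$, called $j$-cells.
For a cell $Q$, let $Q^-$ be the union of its $0$-cells at distance at least $4\ell$ from $\partial Q$. For $P\in\mathbb R^4$ define
\[
 \Lambda_Q=|Q|^{-1}\int_{Q^-}\nabla F\in\mathbb R^4,\qquad A_Q(P)=\sup_u\big(2P\cdot\Lambda_Q-[J]_Q\big),
\]
where $u$ ranges over the solutions in $Q$. This is a non-negative quadratic form, and a maximizer has $[J]_Q=A_Q(P)$.
We always have $A_Q\le C\kappa^{-2}$. On the event of Lemma~\ref{lem:osc}, the divergence theorem in each $0$-cell gives $A_Q\le C\Theta$.
By symmetry, the mean of $A_Q$ for a $j$-cell has the form
\[
 \bar A_j(p,q)=a_j|p|^2+b_j|q|^2+2c_j\,p^\perp\cdot q,\qquad p,q\in\mathbb R^2 .
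\]
Testing with multiples of $u_e$ gives $a_j\ge(1-o(1))h/D$ and $b_j\ge(1-o(1))D/h$ for $j\ge1$. This proves the first claim.

Split $Q$ into smaller cells $Q'$ of generation at least $1$. The omitted strips fill a fraction $O(1/N)$ of $Q$. So Lemma~\ref{lem:osc} shows that $\Lambda_Q$ differs from the mean of the $\Lambda_{Q'}$ by at most $C(\Theta[J]_Q/N)^{1/2}$.
Hence $A_Q$ exceeds the mean of the $A_{Q'}$ by at most $C\Theta^{-9}$.
The sequences $a_j,b_j$ are therefore decreasing up to this error, and lie in $[(C\Theta)^{-1},C\Theta]$. So there is $1\le j\le\log^2\Theta$ with $a_{j+2}/a_j\to1$ and $b_{j+2}/b_j\to1$.

Put $\hat A=\bar A_j+\Theta^{-8}\,\mathrm{Id}$, with coefficients $a,b,c$.
By Hoeffding's inequality, $A_{Q'}\le\hat A$ is an overwhelming event for a $(j+1)$-cell $Q'$. On it, every solution satisfies
\begin{equation}\label{eq:dual}
 [J]_{Q'}\ge\Lambda_{Q'}\cdot\hat A^{-1}\Lambda_{Q'} .
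\end{equation}

We claim that $ab\le1+o(1)$. Let $Q$ be a $(j+2)$-cell, of side $l_0$, and let $P=P_\pm=(a^{-1/2}e_1,\pm b^{-1/2}e_2)$. With $t=c/\sqrt{ab}\in[-1,1]$ we have
\[
 \hat A(P_\pm)=2(1\pm t),\qquad\hat AP_\pm=(1\pm t)(\sqrt a\,e_1,\pm\sqrt b\,e_2).
\]
The form $\hat A-\bar A_{j+2}$ is non-negative, with diagonal entries $o(a)$ and $o(b)$. So some environment in all the above events has $A_Q(P)\ge\hat A(P)-o(1)$. For its maximizer, \eqref{eq:dual} gives
\[
 A_Q(P)\le\hat A(P)+o(1)-\operatorname*{mean}_{Q'\subset Q}\,(\Lambda_{Q'}-\hat AP)\cdot\hat A^{-1}(\Lambda_{Q'}-\hat AP).
\]
Thus the last mean tends to $0$. Put $\tilde F=(F_1/\sqrt a,F_2/\sqrt b)$. In mean square over the cells $Q'\subset Q^-$, the matrix $[\nabla\tilde F]_{Q'}$ is then within $o(1)$ of $(1\pm t)\operatorname{diag}(1,\pm1)$.

Choose a triangle $Q_0\subset Q$ with $|Q_0|\sim|Q|$ whose sides run along rows of cells with two properties. The mean square error in each row is $o(1)$, and the neighbouring rows carry at most a fraction $N^{-1/2}$ of $\int_QJ$.
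The matrix $[\nabla\tilde F]_{Q'}$ determines the differences of the means of $\tilde F$ on the sides of $Q'$. Lemma~\ref{lem:osc} gives $\osc_{Q'}\tilde F=o(l_0)$ along the rows.
So on $\partial Q_0$, the map $\tilde F$ is within $o(l_0)$ of an affine map with gradient $(1\pm t)\operatorname{diag}(1,\pm1)$.

Since $J\ge0$, the degree of $F$ is never negative. With $P_-$, this forces $t\to1$. With $P_+$, the image $F(Q_0)$ has area at least $(4-o(1))\sqrt{ab}\,|Q|$, while $\int_QJ\le(4+o(1))|Q|$. The claim follows, and so $a\le(1+o(1))h/D$.

Now take $u=u_e$, and let $\Lambda\in\mathbb R^2$ be the first half of $\Lambda_{Q'}$. On an overwhelming event, \eqref{eq:dual} gives $[g_e]_{Q'}\ge(1-o(1))|\Lambda|^2$.
Also $\E[g_e]_{Q'}=1$, $\E\Lambda\to e$ and $\E|\Lambda|^2\le D/\kappa$.
It follows that $\Lambda\to e$ and $[g_e]_{Q'}\to1$ in $L^1$. By Lemma~\ref{lem:osc}, also $[\nabla u_e]_{Q'}\to e$ in $L^1$.

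The side of $Q'$ is $\xi\kappa^{-o(1)}$, so averaging over cells proves the second claim.
Along any fixed row of cells of length $Cl$, the argument used for $\partial Q_0$ shows that $u_e-e\cdot x$ varies by $o(l)$ in probability. A grid of such rows with spacing $\delta l$, the maximum principle and $\delta\to0$ give the third claim.
\end{proof}
\end{proposition}

\section{Scaling Limit of the Eddies}

The streamlines, ordered by nesting, form a tree. On it we use the averaged energy of Freidlin and Wentzell \cite{FW}.
Let $\mu$ be the measure which sums over the streamlines of each level and then integrates over levels. Put
\[
 k(\gamma)=\oint_\gamma|\nabla H|,\qquad m(\gamma)=\oint_\gamma|\nabla H|^{-1}.
\]
Fix $\lambda>0$ and $0<\rho<1<M$, and let $\Sc=\A_{\rho r}\setminus\A_{Mr}$. For an eddy $E$ of $\A_{Mr}$ put
\[
 \Ec_E(f,g)=\int_{E\cap\Sc}(\lambda fg+r^{-3/2}\nabla f\cdot\nabla g).
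\]

\begin{definition}
Consider the continuous functions which equal $1$ on $\A_{Mr}$ and are constant on streamlines and on the eddies of $\A_{\rho r}$. Let $V$ be the one which minimizes $\Ec_E(V,V)$ in each $E$, and put
$\Phi_r^{\rho,M}(\lambda)=\lambda r\av{V;\Sc}$.
\end{definition}

In each eddy this is a one-dimensional problem on a finite tree. Truncation shows that $0\le V\le1$.
By the Euler--Lagrange equation, the outward derivative of $V$ with respect to $\mu$ at $\gamma$ is $\lambda r^{3/2}k(\gamma)^{-1}\int_{\gamma^\circ\cap\Sc}V$.
For $x\in\Sc$, let $\mathcal C(x)$ be the chain of streamlines in $\Sc$ which surround $x$. Then
\begin{equation}\label{eq:G}
 V+\lambda GV=1\text{ on }\Sc,\qquad Gg(x)=r^{3/2}\int_{\mathcal C(x)}\frac{\mu(d\gamma)}{k(\gamma)}\int_{\gamma^\circ\cap\Sc}g .
\end{equation}
The operator $G$ is symmetric and non-negative on $L^2(E\cap\Sc)$. With $\nu$ the outer normal, the coarea formula also gives
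\begin{equation}\label{eq:pair}
 \Ec_E(f,V)=\lambda\int_{E\cap\Sc}V\tilde f,\qquad\tilde f(x)=f(x)+\int_{\mathcal C(x)}\frac{\mu(d\gamma)}{k(\gamma)}\oint_\gamma\partial_\nu f .
\end{equation}
In particular, $\Ec_E(V,V)=\lambda\int_{E\cap\Sc}V$. Directly from the definition,
\begin{equation}\label{eq:scaling}
 \Phi_{ar}^{\rho/a,M/a}(a^{-3/2}\lambda)=a^{-1/2}\,\Phi_r^{\rho,M}(\lambda).
\end{equation}

\begin{proposition}\label{prop:limit}
For $\rho$ and $M$ outside a countable set, $\Phi_r^{\rho,M}(\lambda)$ has a limit $\Phi^{\rho,M}(\lambda)$ as $r\to\infty$.
\begin{proof}
Rescale space by $r$. By \cite[th.~1.5]{GPS18}, the configurations at all levels in the critical window converge jointly in the quad-crossing topology. The level parameter $y$ used there has $r^{3/4}\,dc/dy$ converging to a non-zero constant, by \cite{DGLZ}.
Along any sequence $r\to\infty$, we can therefore couple the fields so that, for fixed $y$, the crossing indicator of each fixed quadrilateral converges in probability \cite[lem.~5.1]{SS}.
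At level $0$, the interface between two boundary points of a disc then also converges in probability, and so does its counting measure divided by $r^{7/4}$. This is because the limit measure is a function of the limit curve (\cite{GPS13}, \cite[th.~1.5]{HLS}), which is a function of the limit crossings \cite[th.~6.10]{HS}.

Fix finitely many values of $y$ and a large square. We compare the fields for two large values of $r$.

\emph{Traces and nesting.}
Take $a\ll a'\ll\eps$. Draw vertical lines with spacing $\eps$ and cut them into intervals of length $a$. A \emph{passage} is a path of one colour across the strip between two neighbouring lines.
With high probability, the following statements hold in the square, at the chosen levels.
\begin{enumerate}[(a)]
\item In both fields, every path of one colour and of diameter $\sqrt\eps$ contains a passage. This follows from RSW.
\item In both fields, no point on a line has four arms from $3a$ to $a'/3$, or from $3a'$ to $\eps/3$. This holds because $\alpha_4>1$.
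\item The two fields join the same pairs of boundary intervals, in each colour, within each single or double strip.
\end{enumerate}
By (c), each passage has a copy in the other field with the same end intervals. By (b), the cluster of the copy is unique.

Two consecutive passages of a path have copies in one cluster. Indeed, the piece from the start of the first to the end of the second stays in a double strip. If its ends are within $a'$, then (b) joins the two copies directly. Otherwise this piece has a copy as well, and (b) joins it to both.
So the macroscopic clusters of the two fields correspond, and by (a) corresponding clusters are within Hausdorff distance $C\sqrt\eps$.

A streamline is the interface between an open and a closed cluster. Wherever it crosses a strip, it is flanked by a passage of each. By (b), the clusters of their copies are adjacent near the same point.
So the macroscopic streamlines also correspond, with the same bound on the distance.
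At one level, nesting is read off the adjacency tree of the clusters, since the inside of a streamline is its bounded side in that tree.
A streamline of level $c'>c$ lies in the open cluster of level $c$ which contains its flanking open passages, and (b) preserves this relation. The same holds for $c'<c$ with closed clusters.
Hence traces and nesting converge in probability.

\emph{Lengths.}
Take $\eps\ll\delta\ll\rho$ and divide the square into cells of side $\eps$. Assign each cell to one of finitely many discs of radius $\delta$, which contains it in its central half.
Let $Z^c$ be the set of triangles whose streamline of level $c$ reaches the boundary of their disc.
Cut each circle into many short arcs. Let $N(q)$ be the largest number of triangles of the cell $q$ which lie on the level $0$ interface between the two ends of one such arc.

Let $\gamma$ have level $c$ and diameter at least $\rho$. Let $Y$ be any union of cells which covers $\gamma$ and lies within $4\eps$ of it. We approximate the number of triangles of $\gamma$ in turn by
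\[
 |Z^c\cap Y|,\qquad|Z^0\cap Y|,\qquad\textstyle\sum_{q\subset Y}N(q).
\]
A triangle counted in the first error has two arms up to $\eps$, and four arms from $5\eps$ to $\delta/4$. Their expected number is at most $C_\delta\eps r^{7/4}$.
The second error has mean at most $C\delta^{3/4}r^{7/4}$, by Lemma~\ref{lem:relaxed}.ii and the two arms of $\gamma$ from $3\delta$ to $\rho/4$.
For the third, the half-plane three-arm bound shows that, with high probability, every level $0$ curve from the boundary of a disc into its central half has its ends in different arcs. It is then part of one of the interfaces.
So $N(q)=|Z^0\cap q|$ unless two such curves meet $q$, and this error is bounded like the first.

The same $Y$ serves in both fields, and $r^{-7/4}N(q)$ converges in probability. So the number of triangles of $\gamma$, divided by $r^{7/4}$, converges in probability.
Given the colours at level $c$, the contributions of the triangles to $k(\gamma)$ and $m(\gamma)$ have bounded variance and bounded range of dependence. By symmetry, their means tend to two positive constants as $c\to0$. Hence $r^{-7/4}k(\gamma)$ and $r^{-7/4}m(\gamma)$ converge in probability too.

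\emph{Integration over levels.}
Return to the original units. Let $\Sc_N$ and $G_N$ be defined by the streamlines of $\Sc$ contained in a square of side $Nr$.
For $\rho,M,N$ outside a countable set, at almost every level, almost surely no limit trace is on the borderline of these conditions.
For each $p$, the quantity $r^{-1}\int_{\Sc_N}G_N^p1$ is an integral over $2p+1$ levels. The integrand is a finite sum of products of nesting indicators and of factors $r^{-7/4}m$ and $r^{7/4}/k$.

On $\mathcal G(\rho r,K)$, the rescaled levels are bounded, and $r^{-7/4}k$ and $r^{-7/4}m$ are bounded below. The sum of $r^{-7/4}m$ over the streamlines of one level is bounded in $L^2$, as in Lemma~\ref{lem:area}.
So the integrands are uniformly integrable on events of probability close to $1$, the integrals converge in probability, and $\|G_N\|$ is tight.
Polynomial approximation shows that $r^{-1}\int_{\Sc_N}(1+\lambda G_N)^{-1}1$ converges in probability. It is at most $|\Sc_N|/r$, so its mean converges.
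By \eqref{eq:G}, this mean times $\lambda N^{-2}$ differs from $\Phi_r^{\rho,M}(\lambda)$ only through the eddies near the boundary, that is, by $O(1/N)$.
\end{proof}
\end{proposition}

\begin{remark}
Yao \cite{Yao} has shown that the near-critical interfaces at one fixed parameter converge in law as curves. We do not need convergence as curves, but we do need several levels at once, together with lengths.
\end{remark}

\section{Waiting Time Laws}

From now on $\kappa\to0$, and $T=T(\kappa)$ satisfies, for some fixed $\eps>0$,
\begin{equation}\label{eq:range}
 T\ge\kappa^{-7/13-\eps},\qquad\kappa T\to0 .
\end{equation}
Put $\beta=\beta_\xi$ and
\[
 r=(\kappa T)^{-2/3},\qquad\phi=\kappa^{2/3}T^{-1/3}=\kappa r^{1/2}=1/(rT).
\]
Then $r\to\infty$ and $r/\xi\le\kappa^{2\eps/3}$.

\begin{definition}
The \textbf{operational time} of the tracer and its inverse are
\[
 O_t=\phi\int_0^{Tt}\beta(X_{t'})\,dt',\qquad S^\kappa_u=\inf\{t:O_t>u\}.
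\]
A stationary field $f$, depending on $\kappa$, is \textbf{slow} if $0\le f\le1$ and $\av{|\Lc f|}\le C\phi$.
\end{definition}

A slow field satisfies $\av{|\nabla f|^2}=-\av{f\Lc f}/\kappa\le Cr^{1/2}$.
For $r\le n\le\xi$, the quantity $\epsilon$ of Proposition~\ref{prop:poincare} thus has mean at most $CK^2(r/n)^{1/4}$.
We put $K_n=(n/r)^{c_1}$ and $\Xi=K_\xi\xi$. The constant $c_1>0$ is so small that the factor $(r/n)^{1/4}$ outweighs all the powers of $K_n$ which occur below.

\begin{lemma}\label{lem:slow}
For slow $f$ there is a field $\bar f$ with values in $[0,1]$, constant on the squares of a uniformly shifted grid of side $\Xi$, such that
\[
 \av{\beta_n|f-\bar f|}\le CK_n^{-1/2},\qquad r\le n\le\xi .
\]
\begin{proof}
We may assume that $K_n$ is large. Let $Q$ be a square of side between $K_nn/2$ and $K_nn$.
On the good event around $Q$, use Proposition~\ref{prop:poincare}.i and (G5). Off it, use Lemma~\ref{lem:area} and the Cauchy--Schwarz inequality. This gives a random constant $\hat f_Q$ with
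\[
 \E\big[\beta_n|f-\hat f_Q|\big]_Q\le CK_n^{-1/2}.
\]
Define $\bar f$ by these constants for $n=\xi$. For smaller $n$, subdivide the grid dyadically.
For $n\le n'\le2n$ we have $\beta_{n'}\le C\beta_n$, and $[\beta_{n'}]_Q$ is within $C/K_n$ of $1$ in $L^1$.
So $\av{\beta_{n'}|f-\bar f|}$ is within $CK_n^{-1/2}$ of the mean of $|\hat f_Q-\bar f|$, for every such $n'$.
Sum these errors over the dyadic lengths between $n$ and $\xi$.
\end{proof}
\end{lemma}

The next lemma says that the averaged energy describes the eddies with the exact constant.

\begin{lemma}\label{lem:fick}
For slow $f$, fixed $\rho$ and $j=0,1$,
\[
 \lim_{M\to\infty}\limsup_{\kappa\to0}\Big|r\av{\bar f^j(\lambda fV+r^{-3/2}\nabla f\cdot\nabla V);\Sc}-\Phi_r^{\rho,M}(\lambda)\av{\bar f^{j+1}}\Big|=0 .
\]
\begin{proof}
Consider the eddies of $\A_{Mr}$ whose centroids lie in the square of side $Mr$ around $0$, and let $\Sc_0$ be the part of $\Sc$ in them. With probability tending to $1$, the field $\bar f$ is constant there. We show that $\tilde f$ is close to $\bar f$ on $\Sc_0$.

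Take $n=\rho r$ and a fixed $K\gg M/\rho$. Except with probability $C_\rho/K$, the event $\mathcal G(n,K)$ holds, $\|\nabla f\|_2^2\le K^3n^{5/2}$ and $\|\Lc f\|_1\le K^3\kappa n^{5/2}$.
Apply Lemma~\ref{lem:flux} with $|I|=(r/\xi)n^{-3/4}$. Its last two terms are $O((r/\xi)^{5/4})$. Its first term, integrated over $\sigma$ and summed over the gates in \eqref{eq:count}, is $O((r/\xi)^{1/2}n^{7/4})$.
So each long arc $\alpha$, of any level $c$, has a constant $U(\alpha)$ with
\begin{equation}\label{eq:const}
 \sum_{\text{stable gates of }\alpha}\int_0^1|f(\sigma,c)-U(\alpha)|\,d\sigma=o(n^{7/4}),
\end{equation}
uniformly in $\alpha$. By (G2), \eqref{eq:legs} and the continuity of $f$, the constants of all the legs of a site, and of the arcs which follow them closely, agree up to $o(1)$.

Fix $x\in\Sc_0$, on a streamline $\gamma_x$ without a site. By (G1) and (G3), the major sites cut the chain $\mathcal C(x)$ into at most $K^C$ pieces. On each piece the level is monotone, and the streamlines cross a fixed set of stable gates.
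Let $\gamma'$ be the part of $\gamma$ in these gates, so that $k(\gamma')\ge c_0K^{-4}n^{7/4}$. By \eqref{eq:const}, we may take
$U(\gamma)=k(\gamma')^{-1}\int_{\gamma'}f|\nabla H|$.
Differentiate this in the coordinates $(\sigma,H)$ and integrate the tangential derivatives by parts. Since $0\le f\le1$, we get
\[
 \frac{dU}{d\mu}=\frac1{k(\gamma')}\int_{\gamma'}\partial_\nu f+O(K^C).
\]
The last term integrates to $o(1)$, because $\mu(\mathcal C(x))\le K^Cn^{-3/4}$.
By (G5) and the Cauchy--Schwarz inequality, replacing $\gamma'$ by $\gamma$ in both places changes the integral over the chain by at most
\[
 CK^4n^{-7/4}(K^{-20}n)^{1/2}\|\nabla f\|_2\le CK^{-4}.
\]
The jumps of $U$ at the major sites are $o(1)$. Hence
\[
 \tilde f(x)=f(x)-U(\gamma_x)+U_E+O(K^{-4})+o(1),
\]
where $U_E$ is the value of $U$ at the boundary of the eddy $E$ containing $x$.
By \eqref{eq:const} and (G5), we have $\int_{\Sc_0}|f(x)-U(\gamma_x)|\,dx\le(K^{-20}+o(1))n$.

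The streamline containing $\partial E$ lies in $\A_{Mr}$. It has an arc of diameter $Mr/100$ near $E$, at distance at least $Mr/50$ from its site, on which \eqref{eq:const} holds with the constant $U_E$.
Apply Proposition~\ref{prop:poincare}.i to this arc, at the length $Mr$ and with $K_{Mr}$ in place of $K$. By (G2), a number of order $r^{7/4}$ of its wide gates have $f$ within $1/K_{Mr}$ of $\hat f$ on average. For large $K$, most of them are stable at the length $n$ too.
By Lemmas~\ref{lem:area} and \ref{lem:slow}, $\hat f$ is close to $\bar f$.
Thus $|U_E-\bar f|\le M^{-c_0}$ for all the eddies considered, except with probability $CM^{-c_0}$.

By \eqref{eq:pair}, it follows that
\[
 \frac1{M^2r}\sum_E\big|\Ec_E(f,V)-\bar f\,\Ec_E(V,V)\big|\to0
\]
in probability as $\kappa\to0$, $K\to\infty$ and $M\to\infty$, in this order.
The convergence also holds in $L^1$. Indeed, $\E\sum_E\Ec_E(f,f)\le CM^2r$, while $\sum_E\Ec_E(V,V)\le\lambda|\Sc_0|$ has $L^2$-norm at most $C_\rho M^2r$, so the Cauchy--Schwarz inequality controls the exceptional events.
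Finally, $V\mathbf 1_\Sc\le\mathbf 1_{\A_{\rho r}}$ has range of dependence $CMr=o(\Xi)$. So the mean of $\lambda rV\mathbf 1_\Sc$ over a grid square is $\Phi_r^{\rho,M}(\lambda)+o(1)$ in $L^2$.
\end{proof}
\end{lemma}

\begin{proposition}\label{prop:wait}
There is a constant $c_*\in(0,\infty)$, which does not depend on the choice of $T$, with the following property. For all $\lambda,\theta>0$, the field
\[
 f(x)=E_x\int_0^\infty\theta e^{-\theta u}e^{-\lambda S^\kappa_u}\,du
\]
satisfies $\av{\beta\,|f-\theta/(\theta+c_*\lambda^{1/3})|}\to0$.
\begin{proof}
By the Feynman--Kac formula,
\begin{equation}\label{eq:FK}
 \phi^{-1}\Lc f=\lambda rf-\theta\beta(1-f).
\end{equation}
Testing with $1$ and with $f$ gives
\begin{equation}\label{eq:tests}
 \lambda r\av f=\theta\av{\beta(1-f)},\qquad r\av{\lambda f^2+r^{-3/2}|\nabla f|^2}=\theta\av{\beta f(1-f)}.
\end{equation}
In particular, $f$ is slow.

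We first show that small streamlines carry little of $f$, by a weighted estimate of Agmon type. Test \eqref{eq:FK} with $f\zeta^2$, where $\zeta=\min(e^{ad_r},N)$ and $8a^2=\lambda$.
The drift term vanishes because $\zeta$ is constant on streamlines, and $\zeta=1$ where $\beta\ne0$. So
\[
 \lambda r\av{f^2\zeta^2}\le r^{-1/2}\av{f^2|\nabla\zeta|^2}+\theta\le\tfrac12\lambda r\av{f^2\zeta^2}+\theta .
\]
Let $N\to\infty$. Lemma~\ref{lem:reach} and the Cauchy--Schwarz inequality give
\begin{equation}\label{eq:agmon}
 r\av f\le C_\lambda\sqrt\theta,\qquad\lim_{\rho\to0}\limsup_{\kappa\to0}r\av{f;\A_{\rho r}^\complement}=0 .
\end{equation}

Put $a_j=\av{\bar f^j}$, so that $a_j=\av{\beta f^j}+o(1)$ by Lemma~\ref{lem:slow}. Write $\mathrm{err}$ for terms which vanish as $\kappa\to0$, $M\to\infty$ and $\rho\to0$, in this order.
Testing \eqref{eq:FK} with $1-V$ gives $\lambda\av f=\av{\lambda fV+r^{-3/2}\nabla f\cdot\nabla V}$.
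Outside $\Sc$ we have $\nabla V=0$, and $r\av{f;\Sc^\complement}=\mathrm{err}$ by \eqref{eq:agmon} and Lemma~\ref{lem:area}.
We also have $\Ec_E(f,f)\ge2\bar f\Ec_E(f,V)-\bar f^2\Ec_E(V,V)$.
So \eqref{eq:tests}, Lemma~\ref{lem:fick} and Proposition~\ref{prop:limit} yield
\[
 \theta(1-a_1)=\Phi^{\rho,M}a_1+\mathrm{err},\qquad\theta(a_1-a_2)\ge\Phi^{\rho,M}a_2+\mathrm{err}.
\]
Therefore $a_1=\theta/(\theta+\Phi^{\rho,M})+\mathrm{err}$ and $a_2\le a_1^2+\mathrm{err}$.

Now $a_1$ does not depend on $\rho,M$, and $\Phi^{\rho,M}$ does not depend on $\kappa,T,\theta$. So $\Phi^{\rho,M}(\lambda)$ has a limit $\Phi(\lambda)\in[0,\infty]$, and $\bar f\to\theta/(\theta+\Phi(\lambda))$ in $L^2$.
By \eqref{eq:tests} and \eqref{eq:agmon} we have $\lim(1-a_1)\le C_\lambda\theta^{-1/2}$, so $\Phi(\lambda)<\infty$.
By Lemma~\ref{lem:slow},
\[
 \theta(1-a_1)+o(1)\ge\lambda r\av{f;\A_{Mr}}\ge c_0\lambda M^{-1}(a_1-CM^{-c_1/2}).
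\]
This excludes $a_1\to1$, so $\Phi(\lambda)>0$.
Finally, \eqref{eq:scaling} gives $\Phi(a^{-3/2}\lambda)=a^{-1/2}\Phi(\lambda)$ for all $a>0$. Hence $\Phi(\lambda)=c_*\lambda^{1/3}$.
\end{proof}
\end{proposition}

\section{CTRW Limit Theorem}

Let $\pr^*$ be the joint law of the flow and the tracer when $X_0=0$ and the flow is conditioned on $0\in\A_\xi$. It has density $\beta(0)$ with respect to $\pr$.
Under $\pr$, the flow seen from the tracer is a stationary ergodic Markov process. Hence $O_\infty=\infty$, and under $\pr^*$ this process is stationary and Markov along the times $TS^\kappa_u$.

\begin{lemma}\label{lem:qv}
Put $Q^e_t=\phi\int_0^{Tt}g_e(X_{t'})\,dt'$. Then $Q^e_{S^\kappa_u}\to u$ in $\pr^*$-probability, locally uniformly in $u$.
\begin{proof}
For $q,\theta>0$, let $f(x)=E_x\int_0^\infty\theta e^{-\theta u}\exp(-qQ^e_{S^\kappa_u})\,du$. Then
\[
 \phi^{-1}\Lc f=qg_ef-\theta\beta(1-f).
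\]
Let $f^*$ be the corresponding solution for $\Lc^*$. Duality gives $\av{\beta f}=\av{\beta f^*}$. Averaging gives $q\av{g_ef^*}=\theta\av{\beta(1-f^*)}$, so $f^*$ is slow for $\Lc^*$. We claim that
\begin{equation}\label{eq:equi}
 \av{g_ef^*}-\av{\beta f^*}\to0 .
\end{equation}
This implies $\av{\beta f}\to\theta/(\theta+q)$. The lemma then follows from the continuity theorem for Laplace transforms and monotonicity.

Let $U=\B(0,\Xi/2)$. Write $f^*=f_0+w$ in $U$, where $\Lc^*f_0=0$ and $w=0$ on $\partial U$. Then $|w|\le1$.
Put $Z=\int_U(|\Lc^*f^*|+\kappa|\nabla f^*|^2)$, so that $\E Z\le ChK_\xi^2(r/\xi)^{1/2}$ and $\kappa\int_U|\nabla w|^2\le Z$.
Lemma~\ref{lem:osc} shows that the oscillation of $f_0$ on $U'=\B(0,\Xi/6)$ tends to $0$ in probability.

Extend $w^2$ by zero. It belongs to $C^1\cap W^{2,2}$, and $\|\Lc^*w^2\|_1\le4Z$.
By Proposition~\ref{prop:poincare}.i with $n=\xi$ and $K=K_\xi$, it is close to a constant in $\beta$-mean on $\B(0,\Xi)$. This constant is $o(1)$ because $w=0$ outside $U$. So $[\beta|w|]_{U'}\to0$ in probability.

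Since $\Lc u_e=0$, the Green potential of $Dg_e$ in $U$, for the operator $\Lc$, is at most $(\osc_Uu_e)^2$. By duality, $D\int_Ug_e|w|\le Z(\osc_Uu_e)^2$.
Proposition~\ref{prop:hom} now gives $[g_e|w|]_{U'}\to0$ in probability.
Both $[\beta]_{U'}$ and $[g_e]_{U'}$ tend to $1$ in $L^1$. So both $[\beta f^*]_{U'}$ and $[g_ef^*]_{U'}$ equal $f_0(0)+o(1)$ in $L^1$, which proves \eqref{eq:equi}.
\end{proof}
\end{lemma}

The main result now follows.

\begin{theorem}\label{th:main}
Let $B$ be a standard planar Brownian motion. Let $S$ be an independent subordinator with $\E e^{-\lambda S_u}=\exp(-uc_*\lambda^{1/3})$, and put $L_t=\inf\{u:S_u>t\}$.
Suppose that $T\ge\kappa^{-7/13-\eps}$ for some $\eps>0$ and that $\kappa T\to0$. Put
\[
 R^2=2D\kappa^{-2/3}T^{1/3},\qquad\text{where}\quad C^{-1}|\log\kappa|^{-4}\le D\kappa^{-3/13}\le C|\log\kappa|^4 .
\]
Then, under $\pr^*$ and as $\kappa\to0$,
\[
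 \big(R^{-1}X_{Tt},\,O_t\big)_{t\ge0}\ \Rightarrow\ \big(B_{L_t},\,L_t\big)_{t\ge0}
\]
for the topology of locally uniform convergence. The conditional law given the flow converges to the same limit, in probability.
\begin{proof}
Put $\mathbf u=(u_{e_1},u_{e_2})$ and $Y_t=(\mathbf u(X_{Tt})-\mathbf u(0))/R$. Given the flow, $e\cdot Y$ is a continuous local martingale with quadratic variation $Q^e$.
By Lemma~\ref{lem:qv}, polarization and the martingale central limit theorem, $B^\kappa_u=Y_{S^\kappa_u}$ converges to a standard Brownian motion.
The increments of $Q^e$ over the intervals $[S^\kappa_{u-},S^\kappa_u]$ are uniformly small for bounded $u$. So $Y_t-B^\kappa_{O_t}\to0$ uniformly in probability while $O_t$ is bounded.
We have $R^2/\xi^2=2(D/h)(\xi/r)^{1/2}$, so Proposition~\ref{prop:hom} applies at every fixed multiple of $R$. Its conclusion holds under $\pr^*$ as well, by stationarity and because $[\beta]_{\B(0,R)}\to1$ in $L^1$.
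Therefore $R^{-1}X_{Tt}-B^\kappa_{O_t}\to0$ in the same sense.

Proposition~\ref{prop:wait} and the continuity theorem show that $E_0e^{-\lambda S^\kappa_u}\to\exp(-uc_*\lambda^{1/3})$ in $\pr^*$-probability.
By stationarity and the Markov property, the same holds for each increment of $S^\kappa$, conditionally on the flow and the past of the tracer.
So in every joint limit of the finite-dimensional laws of $(B^\kappa,S^\kappa)$, the two components are L\'evy processes with respect to one filtration, and have the laws of $B$ and $S$.
One is continuous and the other is a pure jump process, so they are independent.

Since $S$ is strictly increasing and unbounded, $(B^\kappa,O)\Rightarrow(B,L)$ locally uniformly. Composition is continuous at continuous paths, which gives the first statement.
The argument is unchanged if $\pr^*$ is conditioned on events which depend on the flow and have probability bounded away from $0$. This gives the second statement.
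\end{proof}
\end{theorem}

The limit is the CTRW limit of \cite{SH} with independent $B$ and $S$, for which the lagging and the leading process coincide.
It is constant on $[1,1+y]$ exactly when its remaining lifetime at time $1$ is at least $y$. The generalized arcsine law \cite{Ber} thus gives the ageing function of the tracer.

\begin{corollary}
Under \eqref{eq:range}, for every $y>0$,
\[
 \lim_{\delta\to0}\lim_{\kappa\to0}\pr^*\Big(\sup_{1\le t\le1+y}|X_{Tt}-X_T|\le\delta R\Big)
 =\frac{\sqrt3}{2\pi}\int_0^{1/(1+y)}\frac{dz}{z^{2/3}(1-z)^{1/3}} .
\]
\end{corollary}

\begin{remark}
The closest earlier result is that of \cite{HIKNP} for periodic flows. There the streamlines within reach of the tracer form a layer whose area is essentially proportional to $(\kappa T)^{1/2}$, which gives the index $1/2$ and displacements of order $t^{1/4}$. Disorder changes the index, and displacements grow like $t^{1/6}$. Theorem~\ref{th:main} also uses and proves, up to logarithms, the law $D\approx\kappa^{3/13}$ of \cite{Isi,FP} for this flow.
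\end{remark}

\begin{remark}
At $T=\kappa^{-7/13}$, the length $R$ is within logarithms of the size $\xi$ of the initial streamline. At $T=1/\kappa$, the length $r$ reaches the lattice spacing. These are the natural ends of the fractional regime, and we make no claim at or beyond them.
\end{remark}

The proof relies on the exponents and scaling limits of percolation on the triangular lattice. We expect the index $1/3$ for smooth stream functions with short-range correlations as well, but we have not proved this.

\end{document}
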